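\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global Solutions of Coupled KPZ Equations in Any Dimension and the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a system of KPZ equations on the torus does not explode if its coupling has a positively spanning family of ``barrier directions''. This condition is open, does not involve the noise, and requires neither an invariant measure nor a Cole--Hopf transform. The result holds in every dimension and in the full subcritical regime. For two components and isotropic coupling, the condition says that an explicit binary cubic has three distinct real roots. The main step bounds a matrix-valued distributional drift by a weighted energy of BMO type.
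\end{abstract}

AMS Subject Classification: 60H17; 60L30; 35K40

Keywords: Coupled KPZ equation, singular SPDE, global solution, quadratic parabolic system, BMO estimate

\section{Introduction}

The subject of this paper is the coupled KPZ equation
\begin{equation}\label{kpz}
\partial_th=\Delta h+\Gamma(\nabla h)+\xi,\qquad (t,x)\in(0,\infty)\times\T^d .
\end{equation}
The unknown $h$ takes values in $\R^n$, and $\nabla h$ in $E:=\R^{n\times d}$. The coupling $\Gamma(p)=\Gamma(p,p)$ is given by a symmetric bilinear map from $E\times E$ to $\R^n$. The noise $\xi$ is a stationary random distribution of parabolic H\"older regularity $\gamma-2$. The equation is subcritical for $\gamma>0$, and space-time white noise in dimension $d=1$ corresponds to $\gamma<1/2$. Such systems were introduced by Erta\c s and Kardar~\cite{EK} as models of drifting lines. They also arise in nonlinear fluctuating hydrodynamics~\cite{FSS}.

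Hairer~\cite{H13,H14} gave a meaning to \eqref{kpz} after renormalisation, and the theory developed in~\cite{BHZ,CH,BCCH} provides a local solution throughout the subcritical regime. For $n=1$, global solutions come from the Cole--Hopf transform~\cite{BG,GP} or from maximum principles~\cite{ZZZ}. Recently Sauer and Steele~\cite{SS}, adapting the method of Esquivel and Schwarzfischer~\cite{ES}, obtained global solutions of the scalar generalised KPZ equation in the full subcritical regime by comparison with solutions started from constants. For $n\ge2$ there is in general no comparison principle, and explosion can occur even when $\xi=0$. Funaki and Hoshino~\cite{FH} treated $d=1$ and white noise under the \emph{trilinear condition}, which requires $\Gamma$ to be totally symmetric with respect to the noise covariance. White noise is then invariant for $\partial_xh$, which gives a global solution for almost every initial value; Hairer and Mattingly~\cite{HM} extended this to every initial value. It is also noted in~\cite{FH} that Cole--Hopf applies to couplings that can be decoupled by a linear change of variables. For a given noise, both classes are nowhere dense. To our knowledge, global existence was not known for any open set of couplings, nor for any singular system in dimension $d\ge2$ that does not reduce to scalar equations.

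We call $a\in\R^n$ a \emph{barrier direction} of $\Gamma$ if
\begin{equation}\label{barrier}
a\cdot\Gamma(p)<0\quad\text{for all }p\in E\setminus\{0\}\text{ with }a^\top p=0 .
\end{equation}
We prove that \eqref{kpz} has a global solution, for every H\"older initial value, whenever the barrier directions positively span $\R^n$ (Theorem~\ref{global}). This is a strict form of the a priori boundedness condition used by Xing and \v Zitkovi\'c~\cite{XZ} for quadratic backward SDEs. It holds in a neighbourhood of every decoupled system $\Gamma^i(p)=\lambda_i|p^i|^2$ with all $\lambda_i\neq0$. It is not a smallness condition: for the Erta\c s--Kardar model
\begin{equation}\label{EK}
\begin{split}
\partial_th^1&=\Delta h^1+\tfrac12\lambda_\parallel|\nabla h^1|^2+\tfrac12\lambda_\times|\nabla h^2|^2+\xi^1,\\
\partial_th^2&=\Delta h^2+\lambda_\perp\nabla h^1\cdot\nabla h^2+\xi^2,
\end{split}
\end{equation}
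it holds in the whole region $\lambda_\times(2\lambda_\perp-\lambda_\parallel)>0$. For two components it is sharp in the sense of Theorem~\ref{two}. It is not necessary in general (it fails for $\Gamma=0$ and $n\ge2$), and it does not contain the trilinear class. We do not treat unequal viscosities.

As in~\cite{ES,SS}, we use a solution $Y$ started from a constant. The difference $v=h-Y$ solves
\begin{equation}\label{veq}
\partial_tv=\Delta v+B\nabla v+\Gamma(\nabla v),
\end{equation}
where $B$ is a matrix-valued distribution of regularity $\gamma-1$. Because $B$ mixes the components, it is not a transport term, and it destroys the maximum principle for $a\cdot v$. We show that its effect on $e^{\lambda a\cdot v}$ is a small multiple of the weighted energy that the strict inequality in \eqref{barrier} provides, \emph{whatever the size of $v$} (Proposition~\ref{drift}).

Section 2 recalls the local theory, proves two linear estimates, and states our results. Section 3 contains the a priori estimates for \eqref{veq}, and Section 4 the proof of global existence. Section 5 deals with two components.

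\section{Preliminaries and statement of main results}

Functions on $\T^d=\R^d/\mathbb Z^d$ are viewed as periodic functions on $\R^d$. We write $L:=\partial_t-\Delta$, $G$ for the heat kernel on $\R^{1+d}$, and $P_t$ for the heat semigroup. For $z=(t,x)$, put $|z|:=\max(|t|^{1/2},|x|)$ and $rz:=(r^2t,rx)$. Let $Q_r(z)$ be the ball of radius $r$ about $z$, and $Q_r:=Q_r(0)$.

Fix an irrational $\gamma\in(0,1)$ and put $\sigma:=1-\gamma/2$. With $\delta_u\phi:=\phi(\cdot+u)-\phi$ and $\|\cdot\|_1$ the norm of $L^1(\R^{1+d})$, set
\[
\|\phi\|_*:=\|\phi\|_1+\sup_{u\ne0}|u|^{-\sigma}\|\delta_u\phi\|_1 .
\]
To estimate this norm it suffices to consider $|u|\le1$. On a given set, $[V]_{1+\gamma}$ is the least constant $K$ such that
\[
|V(z')-V(z)-\nabla V(z)(x'-x)|\le K|z'-z|^{1+\gamma},\qquad |\nabla V(z')-\nabla V(z)|\le K|z'-z|^{\gamma},
\]
and $\|V\|_{1+\gamma}:=\sup|V|+\sup|\nabla V|+[V]_{1+\gamma}$. Constants $C$ may change from line to line.

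We use the regularity structure associated with \eqref{kpz} in~\cite{BHZ}, with noise symbols $\Xi$ of degree $\gamma-2$. Models are periodic and admissible. Let $\mathcal D^{\mu,\eta}_\alpha$ be the space of periodic modelled distributions on $(s,s+\tau]\times\T^d$, $\tau\le1$, of order $\mu$, with singularity exponent $\eta$ at time $s$, and with values in a sector of regularity $\alpha$ \cite[Definition 6.2]{H14}. Its norm bounds uniformly the coefficients of degree at most $\eta$. Let $\mathscr D$ be the abstract gradient, $\mathcal I$ the abstract integration map, and $\mathcal P$ the abstract heat convolution from time $s$.

\begin{lem}\label{calculus}
The following hold, with constants depending only on the exponents and on a bound for the model.

(i) $\mathscr D$ is bounded from $\mathcal D^{\mu,\eta}$ to $\mathcal D^{\mu-1,\eta-1}$. The product is bounded from $\mathcal D^{\mu_1,\eta_1}_{\alpha_1}\times\mathcal D^{\mu_2,\eta_2}_{\alpha_2}$ to $\mathcal D^{\mu,\eta}_{\alpha_1+\alpha_2}$, where
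\[
\mu=(\mu_1+\alpha_2)\wedge(\mu_2+\alpha_1),\qquad \eta=(\eta_1+\alpha_2)\wedge(\eta_2+\alpha_1)\wedge(\eta_1+\eta_2).
\]

(ii) Let $\mu>0$ and $\eta$ be non-integers, $\eta\wedge\alpha>-2$, and $\nu>0$. Then $\mathcal P$ maps $\mathcal D^{\mu,\eta}_\alpha$ to $\mathcal D^{\mu+2,(\eta\wedge\alpha)+2-\nu}$ with norm at most $C\tau^{\nu/2}$.

(iii) Suppose that all non-polynomial symbols of the sector have degree at least $\beta\in(0,\mu)\setminus\mathbb N$. Then reconstruction is bounded from $\mathcal D^{\mu,\eta}$ to the parabolic space $C^\beta$ on $[s+\tau',s+\tau]\times\T^d$, with a constant depending also on $\tau'>0$. If $\beta>1$, the gradient of the reconstruction is the coefficient of $X$.
\end{lem}

These are Propositions 6.12 and 6.15, Theorem 7.1 with Lemma 7.3, and Proposition 3.28 of~\cite{H14}. From now on, fix $\mu$ with $\max(1+\gamma,2-\gamma)<\mu<2$. Let $\xi_\eps$ be smooth stationary random fields on $\R\times\T^d$ with all moments finite, and let $Z_\eps$ be their BPHZ models~\cite{BHZ}.

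\begin{lem}\label{local}
Let $0<\eta<\gamma$ and $h_0\in C^\eta(\T^d;\R^n)$.

(i) For each model $Z$, the equation
\begin{equation}\label{abstract}
\mathbf H=\mathcal P\big(\Gamma(\mathscr D\mathbf H)+\Xi\big)+P_{\cdot-s}h_0
\end{equation}
has a unique solution in $\mathcal D^{\mu,\eta}$ for small $\tau$. Both $\tau$ and the norm of $\mathbf H$ are controlled by bounds for $Z$ and $\|h_0\|_{C^\eta}$. The reconstruction $h$ extends to a maximal solution on $[s,T^*)$. If $T^*<\infty$, then $\|h(t)\|_{C^{\eta'}}$ is unbounded as $t\uparrow T^*$, for every $\eta'\in(0,\eta]$. If $Z_\eps\to Z$ and $T<T^*$, the solutions $h_\eps$ for $Z_\eps$ exist on $[s,T]$ for small $\eps$ and converge uniformly to $h$.

(ii) There are a deterministic linear map $M_\eps:E\to\R^n$ and a vector $C_\eps$ such that $h_\eps$ is smooth for $t>s$ and solves
\begin{equation}\label{renorm}
Lh_\eps=\Gamma(\nabla h_\eps)+M_\eps\nabla h_\eps+C_\eps+\xi_\eps .
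\end{equation}
If $\mathscr D\mathbf H$ in \eqref{abstract} is replaced by $p+\mathscr D\mathbf H$ with $p\in E$, then $\nabla h_\eps$ in \eqref{renorm} is replaced by $p+\nabla h_\eps$.
\end{lem}

Part (i) is \cite[Theorem 7.8, Proposition 7.11, Corollary 7.12]{H14}. The explosion time does not depend on the H\"older exponent, since $h(t)$ is controlled in $C^\gamma$ at positive times by Lemma~\ref{calculus}(iii). Part (ii) is the main result of~\cite{BCCH}: the counterterm is a linear combination of the elementary differentials of trees of negative degree, with coefficients independent of the nonlinearity. Here a tree with $j\ge1$ noises, $k$ free gradient arguments and polynomial decorations of degree $l$ has degree $j\gamma-2+k+l$. So $k+l\le1$, and the counterterm is affine in $\nabla h_\eps$. The elementary differentials of $\Gamma(p+\cdot)$ are those of $\Gamma$ translated by $p$, which gives the last assertion. For noises whose law is invariant under $x\mapsto-x$ one has $M_\eps=0$, but we do not use this.

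The next two lemmas are $L^1$ variants of the reconstruction theorem and the Schauder estimate; compare~\cite{HL,OW}. We prove them in the form needed below.

\begin{lem}\label{pairing}
Let $V$ and $\phi$ be smooth and compactly supported in $\R^{1+d}$, with $\|V\|_{1+\gamma}\le\theta$. For $r>0$ and $r_k:=2^{-k}r$,
\begin{equation}\label{pair}
\Big|\int\phi\, LV\Big|\le C\theta\Big(r^{\gamma-1}\|\phi\|_1+\sum_{k\ge0}\frac{r_k^{\gamma-1}}{|Q_{r_k}|}\int_{Q_{r_k}}\|\delta_u\phi\|_1\,du\Big).
\end{equation}
In particular, $|\int\phi\,LV|\le C\theta\|\phi\|_*$.
\end{lem}

\begin{proof}
Let $\rho$ be an even mollifier supported in $Q_1$, and let $\rho_k$ be its rescaling to $Q_{r_k}$. Since $L\rho_k$ annihilates affine functions of $x$, we have $|LV*\rho_k|\le C\theta r_k^{\gamma-1}$. By telescoping,
\[
\int\phi\,LV=\int(LV*\rho_0)(\phi*\rho_0)+\sum_{k\ge0}\int\big(LV*(\rho_{k+1}+\rho_k)\big)\big(\phi*(\rho_{k+1}-\rho_k)\big).
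\]
Also $\phi*(\rho_{k+1}-\rho_k)=\int(\rho_{k+1}-\rho_k)(u)\,\delta_u\phi\,du$, and \eqref{pair} follows. For the last assertion take $r=1$ and note that $\gamma-1+\sigma>0$.
\end{proof}

\begin{lem}\label{schauder}
Let $U,g$ be real-valued and $\Omega,V$ vector-valued smooth functions. Suppose that $U,g,\Omega$ are supported in $Q_1$, that $V$ is supported in $Q_3$ with $\|V\|_{1+\gamma}\le\theta$, and that $LU=\Omega\cdot LV+g$. Put $N:=\theta\|\Omega\|_*+\|g\|_1$. Then
\begin{align}
\|\nabla U-\Omega\cdot\nabla V\|_*&\le CN,\label{sch1}\\
\|\delta_uU-\Omega\cdot\delta_uV\|_1&\le CN|u|^{2\sigma}\qquad\text{for }u=(t,0),\ |u|\le1.\label{sch2}
\end{align}
\end{lem}

\begin{proof}
Call a smooth function $\varphi$ \emph{adapted} to the scale $r\le16$ if it is supported in $Q_{2r}$, $|\varphi|\le Cr^{-d-2}$ and $|\delta_u\varphi|\le C|u|r^{-d-3}$. Define
\[
\mathcal T_\varphi(z):=\int\varphi(z-z')\big[(\Omega(z')-\Omega(z))\cdot LV(z')+g(z')\big]\,dz' .
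\]
For adapted $\varphi$ we claim that
\begin{equation}\label{adapted}
|\varphi*LV|\le C\theta r^{\gamma-1},\qquad \|\mathcal T_\varphi\|_1\le CN .
\end{equation}
The first bound follows from \eqref{pair}. For the second, put $\phi_z(z'):=\varphi(z-z')(\Omega(z')-\Omega(z))$. Then $\int\|\phi_z\|_1\,dz\le Cr^\sigma\|\Omega\|_*$, and for $|u|\le r$,
\[
\int\|\delta_u\phi_z\|_1\,dz\le C\Big(|u|^\sigma+\frac{|u|}r\,r^\sigma\Big)\|\Omega\|_*\le C|u|^\sigma\|\Omega\|_* .
\]
Applying \eqref{pair} to $\phi_z$ and integrating in $z$ proves the claim. We also have the identity
\begin{equation}\label{shift}
\delta_u\mathcal T_\varphi=\mathcal T_{\delta_u\varphi}-\delta_u\Omega\cdot(\varphi*LV)(\cdot+u).
\end{equation}

On $Q_8\setminus\{0\}$, write $G=\sum_rG_r$, where $r$ runs over $16,8,4,\dots$ and $G_r(z)=r^{-d}G_1(z/r)$, with $G_1$ smooth and supported in $Q_1$. The functions $r^{-2}G_r$ and $r^{-1}\nabla G_r$ are adapted to the scale $r$. For $|u|\le r$, so is $|u|^{-1}\delta_u\nabla G_r$, and so is $|u|^{-2}\delta_uG_r$ if $u=(t,0)$.

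Since $U=G*LU$ and $V=G*LV$, we have on $Q_3$
\[
\nabla U-\Omega\cdot\nabla V=\sum_r\mathcal T_{\nabla G_r}.
\]
The left side is supported in $Q_1$. By \eqref{adapted}, the term of scale $r$ has $L^1$ norm at most $CNr$. For $r\ge|u|$, its increment has $L^1$ norm at most $CN(|u|+r^\gamma|u|^\sigma)$, by \eqref{shift}. So for $|u|\le1$ the increment of the sum is bounded by $CN(|u|\log(2/|u|)+|u|^\sigma)$. This proves \eqref{sch1}.

Similarly, $\delta_uU-\Omega\cdot\delta_uV$ is supported in $Q_2$, where it equals $\sum_r\mathcal T_{\delta_uG_r}$. Each term with $r\ge|u|$ has $L^1$ norm at most $CN|u|^2$. For $r<|u|$, \eqref{shift} gives the bound $CN(r^2+r^{1+\gamma}|u|^\sigma)$. As $1+\gamma+\sigma>2$, the sum is at most $CN|u|^2\log(2/|u|)$, which proves \eqref{sch2}.
\end{proof}

Our assumptions are as follows.

\medskip
$(\mathscr A1)$ The BPHZ models $Z_\eps$ converge in probability, locally in time, to a model $Z$.

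\medskip
$(\mathscr A2)$ There are barrier directions $a_1,\dots,a_{k_0}$ of $\Gamma$ which positively span $\R^n$. That is, they span $\R^n$, and $\sum_k\beta_ka_k=0$ for some $\beta_k>0$.

\medskip
$(\mathscr A3)$ $B$ is a smooth function on $[t_0,t_1]\times\T^d$ whose values are linear maps $E\to\R^n$, and there is a smooth function $V$ of the same kind with
\[
|\nabla V|\le\tfrac12,\qquad [V]_{1+\gamma}\le K,\qquad |B(\Id+\nabla V)-LV|\le K .
\]
Here $\nabla V$ is the linear map $p\mapsto\nabla(Vp)$ on $E$, with the operator norm.

\medskip
By the BPHZ theorem~\cite{CH,HS}, $(\mathscr A1)$ holds for mollified space-time white noise when $d=1$ and $\gamma<1/2$, with any covariance between the components. For $d\ge2$ and any $\gamma\in(0,1)$, it holds for mollified Gaussian fields whose covariance is a kernel of parabolic order $2\gamma'-4$ with $\gamma'>\gamma$. By the solution of \eqref{kpz} we mean the maximal solution for $Z$.

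Assumption $(\mathscr A3)$ says that $B$ has a corrector, as in homogenization~\cite{AL}. It puts no bound on $\sup|B|$, and we shall verify it uniformly in $\eps$.

By compactness of the unit sphere of $E$, $(\mathscr A2)$ gives $\lambda,\kappa>0$ such that
\begin{equation}\label{finsler}
a_k\cdot\Gamma(p)\le\lambda|a_k^\top p|^2-\kappa|p|^2,\qquad p\in E,\quad 1\le k\le k_0 .
\end{equation}
Hence $(\mathscr A2)$ is an open condition on $\Gamma$. It is invariant under linear changes of the unknown. It is also unaffected by adding an advection term $p\,\ell(p)$ to $\Gamma(p)$, with $\ell:E\to\R^d$ linear. For $\Gamma^i(p)=|p^i|^2$, where $p^i$ is the $i$th row of $p$, it holds with the vectors $-\sum_je_j$ and $e_i-\frac1n\sum_{j\ne i}e_j$, $1\le i\le n$, by the Cauchy--Schwarz inequality. It therefore also holds near the Nash system $\Gamma^i(p)=\frac12|p^i|^2+\sum_{j\neq i}p^j\cdot p^i$.

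We can now state our results. The first is deterministic.

\begin{thm}\label{apriori}
Assume $(\mathscr A2)$ and $(\mathscr A3)$, and let $v$ be a smooth solution of \eqref{veq} on $[t_0,t_1]\times\T^d$.

(i) There is $C$, depending only on $\Gamma$, the $a_k$, $\gamma$ and $K$, such that for all $k$ and $t$,
\[
\max_xa_k\cdot v(t,x)\le\max_xa_k\cdot v(t_0,x)+C(1+t-t_0).
\]

(ii) If $|v|\le R$ and $\tau_1>0$, there are $\alpha>0$ and $C$, depending in addition only on $R$ and $\tau_1$, such that $\|v(t)\|_{C^\alpha}\le C$ for $t\in[t_0+\tau_1,t_1]$.
\end{thm}

\begin{thm}\label{global}
Assume $(\mathscr A1)$ and $(\mathscr A2)$, and let $0<\eta<\gamma$. Almost surely, for every $h_0\in C^\eta(\T^d;\R^n)$, the solution of \eqref{kpz} with $h(0)=h_0$ exists for all time and satisfies
\begin{equation}\label{supbound}
\sup_{t\le T}\|h(t)\|_\infty\le C\|h_0\|_\infty+C_T,\qquad T>0 .
\end{equation}
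Here $C$ depends only on the $a_k$, and the finite random variable $C_T$ does not depend on $h_0$. For each $h_0$, the solutions of \eqref{renorm} are global and converge to $h$ in probability, uniformly on $[0,T]\times\T^d$ for every $T$.
\end{thm}

\begin{thm}\label{two}
Let $n=2$ and $\Gamma(\nabla h)=\sum_{i=1}^dg(\partial_ih)$, where $g:\R^2\to\R^2$ is homogeneous quadratic. Suppose that the cubic form $\mathcal C(q):=q_1g_2(q)-q_2g_1(q)$ has nonzero discriminant. The following are equivalent.

(a) $\mathcal C$ vanishes on three distinct real lines.

(b) $(\mathscr A2)$ holds.

(c) For every linear form $\ell$ on $\R^2$, every noise satisfying $(\mathscr A1)$ and every smooth initial value, the equation with $g(q)+\ell(q)q$ in place of $g(q)$ has almost surely a global solution.
\end{thm}

\section{A priori estimates: the proof of Theorem~\ref{apriori}}

\subsection{Estimation of the singular drift}

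Let $\mathscr Z$ be the set of smooth $\zeta\ge0$ supported in $Q_1$ whose partial derivatives of order at most two are bounded by $1$. By Taylor's formula, such functions satisfy $|\nabla\zeta|^2\le C\zeta$.

\begin{prop}\label{drift}
Assume $(\mathscr A3)$, and let $v$ be smooth with $|Lv-B\nabla v|\le\Lambda|\nabla v|^2$. Let $\omega:\R^n\to(0,\infty)$ be such that $\log\omega$ is $\Lambda$-Lipschitz, and let $f:\R^n\to\R^n$ be smooth with $|f|+|Df|\le\omega$. There are $r_0>0$ and $C$, depending only on $n,d,\gamma,K,\Lambda$, such that
\begin{equation}\label{driftest}
\Big|\int\zeta\Big(\frac{z-z_0}r\Big)f(v)\cdot B\nabla v\,dz\Big|\le Cr^\gamma\int_{Q_{2r}(z_0)}\omega(v)\big(r^{-2}+|\nabla v|^2\big)\,dz
\end{equation}
whenever $\zeta\in\mathscr Z$, $r\le r_0$ and $Q_{4r}(z_0)\subset[t_0,t_1]\times\R^d$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to unit scale.}

Replace $v$, $B$ and $V$ by $v(z_0+rz)$, $rB(z_0+rz)$ and
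\[
r^{-1}\big[V(z_0+rz)-V(z_0)-r\nabla V(z_0)x\big]\big(\Id+\nabla V(z_0)\big)^{-1}.
\]
Then multiply the new $V$ by a fixed cutoff which equals $1$ on $Q_2$ and is supported in $Q_3$. The inequality $|Lv-B\nabla v|\le\Lambda|\nabla v|^2$ is preserved. With $\theta:=CKr^\gamma$ and $r\le1$, we have
\[
\|V\|_{1+\gamma}\le\theta,\qquad B(\Id+\nabla V)=LV+b,\quad |b|\le\theta\ \text{ on }Q_2 .
\]
Take $r_0$ so small that $\theta\le1/2$, and put $w:=(\Id+\nabla V)^{-1}\nabla v$. Then $|w|\le2|\nabla v|$ and $B\nabla v=(LV+b)w$ on $Q_2$. We have to show that, for small $\theta$,
\begin{equation}\label{unit}
\Big|\int\zeta f(v)\cdot(LV+b)w\Big|\le C\theta\int_{Q_2}\omega(v)(1+|\nabla v|^2).
\end{equation}

\emph{Step 2. Localization in the values of $v$.}

Fix a smooth $\chi$ equal to $1$ on $[-1,1]^n$ and supported in $(-2,2)^n$. Fix also a smooth partition of unity $\pi_m=\pi(\cdot-m)$, $m\in\mathbb Z^n$, with $\pi$ supported in $(-1,1)^n$. Define
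\[
\Theta_m(y):=\chi(y-m)\,(1,y-m)\in\R^{1+n},\qquad S_m:=\{z\in Q_2:v(z)\in m+(-2,2)^n\},
\]
\[
\mathcal E_m:=\int_{S_m}(1+|\nabla v|^2),\qquad W_m:=\zeta\,D\Theta_m(v)\,w,\qquad J_m:=\sup_{0<|u|\le1}|u|^{-2\sigma}\int\zeta\,|\delta_u\Theta_m(v)|^2,
\]
and $A_m:=\|W_m\|_*+J_m+\mathcal E_m$. Since $v$ is smooth, these numbers are finite, and only finitely many are nonzero.

Let $\phi$ be smooth and supported in $m+[-1,1]^n$, with $|\phi|+|D\phi|\le1$. We claim that
\begin{equation}\label{product}
\|\zeta\phi(v)w\|_*\le CA_m .
\end{equation}
First, $|\phi(y)-\phi(y')|\le C|\Theta_m(y)-\Theta_m(y')|$ for all $y,y'$. To see this, we may assume that $y\in m+[-1,1]^n$, so that $\Theta_m(y)=(1,y-m)$. Put $\chi':=\chi(y'-m)$. If $\chi'=0$, then $|\Theta_m(y)-\Theta_m(y')|\ge1$. Otherwise $|y'-m|\le2\sqrt n$, and we use
\[
y-y'=\big[(y-m)-\chi'(y'-m)\big]-(1-\chi')(y'-m).
\]
Next, $D\Theta_m=(0,\Id)$ on the support of $\phi$, so $\zeta\phi(v)w$ consists of the last $n$ rows of $\phi(v)W_m$. For $|u|\le1$, the Cauchy--Schwarz inequality gives
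\[
\|\delta_u(\phi(v)W_m)\|_1\le\|\delta_uW_m\|_1+C\int_{S_m}\zeta\,|\delta_u\Theta_m(v)|\,|\nabla v|\le|u|^\sigma\big(\|W_m\|_*+CJ_m^{1/2}\mathcal E_m^{1/2}\big).
\]
This proves \eqref{product}.

\emph{Step 3. A recursive inequality for $A_m$.}

Let $\Theta$ be a component of $\Theta_m$, and put $U:=\zeta\Theta(v)$. Regard $V$ as the vector of its entries. Let $\Omega$ be the vector with entries $\zeta\,\partial_i\Theta(v)w^j$, arranged so that $\Omega\cdot V=\zeta D\Theta(v)Vw$. Then $LU=\Omega\cdot LV+g$, where
\[
g=\zeta D\Theta(v)(bw+Lv-B\nabla v)-\zeta\sum_{i=1}^dD^2\Theta(v)(\partial_iv,\partial_iv)-2\nabla\zeta\cdot\nabla(\Theta(v))+\Theta(v)L\zeta .
\]
Thus $\|g\|_1\le C\mathcal E_m$. Write $m'\sim m$ if $|m'-m|_\infty\le2$. We have $\partial_i\Theta=\sum_{m'\sim m}\pi_{m'}\partial_i\Theta$, so \eqref{product} gives $\|\Omega\|_*\le C\sum_{m'\sim m}A_{m'}$. Hence Lemma~\ref{schauder} applies, with $N\le CN_m$, where
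\[
N_m:=\theta\sum_{m'\sim m}A_{m'}+\mathcal E_m .
\]

We first bound $J_m$. For $u=(t,0)$ with $|u|\le1$, we have $|\delta_u\zeta|\le|u|^2$, $|\delta_uV|\le|u|$ and $\zeta\delta_u\Theta(v)=\delta_uU-(\delta_u\zeta)\Theta(v(\cdot+u))$. By \eqref{sch2},
\[
\zeta|\delta_u\Theta(v)|\le F_u+C|u|\,\zeta\,1_{S_m}|\nabla v|,\qquad \|F_u\|_1\le CN_m|u|^{2\sigma}.
\]
Multiply by the bounded function $|\delta_u\Theta(v)|$ and apply Young's inequality to the last term. This gives $\int\zeta|\delta_u\Theta(v)|^2\le CN_m|u|^{2\sigma}$. A further spatial shift by $x$ contributes at most $C|x|^2\int_{Q_2}|\nabla(\Theta(v))|^2\le C|x|^2\mathcal E_m$. Therefore $J_m\le CN_m$.

We now bound $W_m$. Since $\nabla v=w+(\nabla V)w$,
\[
\nabla U-\Omega\cdot\nabla V=\zeta D\Theta(v)w+\Theta(v)\nabla\zeta .
\]
The left side is controlled by \eqref{sch1}. For $|u|\le1$, the set of $z\in Q_1$ where $\delta_u\Theta(v)\neq0$ has measure at most $2\mathcal E_m$. Using $|\nabla\zeta|^2\le C\zeta$, we obtain
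\[
\|\delta_u(\Theta(v)\nabla\zeta)\|_1\le C|u|\,\mathcal E_m+C|u|^\sigma J_m^{1/2}\mathcal E_m^{1/2}\le CN_m|u|^\sigma .
\]
Also $\|\Theta(v)\nabla\zeta\|_1\le C\mathcal E_m$. Hence $\|W_m\|_*\le CN_m$, and altogether
\begin{equation}\label{recursion}
A_m\le C\theta\sum_{m'\sim m}A_{m'}+C\mathcal E_m .
\end{equation}

\emph{Step 4. Summation.}

Multiply \eqref{recursion} by $\omega(m)$ and sum over $m$. The values of $\omega$ at neighbouring points are comparable, with a constant depending only on $n$ and $\Lambda$. For small $\theta$ we can therefore absorb the first term on the right, and we get
\[
\sum_m\omega(m)A_m\le C\sum_m\omega(m)\mathcal E_m\le C\int_{Q_2}\omega(v)(1+|\nabla v|^2).
\]
Writing $f=\sum_m\pi_mf$ and using \eqref{product}, we have $\|\zeta f(v)\otimes w\|_*\le C\sum_m\omega(m)A_m$. Now \eqref{unit} follows from Lemma~\ref{pairing} and $|b|\le\theta$.
\end{proof}

\subsection{Estimation of the solution}

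We apply an exponential transformation to one scalar unknown at a time. Its supremum norm and a BMO norm are estimated together, and the coupling is absorbed on a short time interval. This technique is used by Hu and Tang~\cite{HT} for diagonally quadratic backward SDEs. The H\"older estimate is a hole-filling argument with a Lyapunov function, in the manner of~\cite{St,BF,XZ}.

\medskip
\emph{Step 1. Exponential transformation.}

Put $\psi_k(y):=e^{\lambda a_k\cdot y}$ and $F_k:=D\psi_k(v)\cdot B\nabla v$. By \eqref{veq} and \eqref{finsler},
\begin{equation}\label{subsol}
L\psi_k(v)+\lambda\kappa\,\psi_k(v)|\nabla v|^2\le F_k .
\end{equation}
Proposition~\ref{drift} applies with $f=D\psi_k$ and $\omega=C\psi_k$. Assume for now that $t_1-t_0\le r_0^2$, and define the finite number
\[
\mathcal N_k:=\sup_{t\in[t_0,t_1],\,x}\Big\{\psi_k(v(t,x))+\lambda\kappa\int_{t_0}^tP_{t-s}\big(\psi_k(v(s))|\nabla v(s)|^2\big)(x)\,ds\Big\}.
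\]
Let $Q_{4r}(z_0)\subset[t_0,t_1]\times\R^d$. Evaluating at $z=z_0+(9r^2,0)$, and using $G(z-\cdot)\ge r^{-d}/C$ on $Q_{2r}(z_0)$, we see that the integral on the right of \eqref{driftest} is at most $Cr^d\mathcal N_k$. Thus
\begin{equation}\label{cell}
\Big|\int\zeta\Big(\frac{z-z_0}r\Big)F_k(z)\,dz\Big|\le Cr^{d+\gamma}\mathcal N_k,\qquad\zeta\in\mathscr Z .
\end{equation}

Let $t_0\le t'<t\le t_1$. Take a Whitney partition of unity $(\chi_j)$ of $(t',t)$. Here $\chi_j\ge0$ is supported in $(s_j-r_j^2,s_j+r_j^2)$, the point $s_j$ is at distance at least $16r_j^2$ from $t'$ and $t$, and
\[
|\chi_j'|\le Cr_j^{-2},\qquad|\chi_j''|\le Cr_j^{-4},\qquad\sum_jr_j^\gamma\le C(t-t')^{\gamma/2}.
\]
For each $j$, take also a partition of unity of $\R^d$ at scale $r_j$, centred at the points $x_{jl}$ of a lattice with mesh comparable to $r_j$. The Gaussian bounds for $G$ and its derivatives give
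\[
\chi_j(s)G(t-s,x-x')=\sum_lc_{jl}\,\zeta_{jl}\Big(\frac{(s,x')-(s_j,x_{jl})}{r_j}\Big),
\]
with $\zeta_{jl}\in\mathscr Z$ and $0\le c_{jl}\le C(t-s_j)^{-d/2}\exp\big(-|x-x_{jl}|^2/(C(t-s_j))\big)$. In particular $\sum_lc_{jl}r_j^d\le C$. Summing \eqref{cell} over $l$ and $j$, we obtain
\[
\Big|\int_{t'}^tP_{t-s}F_k(s)(x)\,ds\Big|\le C(t-t')^{\gamma/2}\mathcal N_k .
\]
With \eqref{subsol} and Duhamel's formula, this yields
\begin{equation}\label{main}
\begin{split}
\psi_k(v(t,x))+\lambda\kappa\int_{t'}^tP_{t-s}\big(\psi_k(v(s))|\nabla v(s)|^2\big)(x)\,ds&\\
\le P_{t-t'}\big(\psi_k(v(t'))\big)(x)+C(t-t')^{\gamma/2}\mathcal N_k&.
\end{split}
\end{equation}

\emph{Step 2. Estimate of the supremum norm.}

Choose $\tau_0\le r_0^2$ such that $C\tau_0^{\gamma/2}\le1/2$ for the constant in \eqref{main}. This $\tau_0$ does not depend on $v$. If $t_1-t_0\le\tau_0$, we take $t'=t_0$ and the supremum over $(t,x)$ to get
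\begin{equation}\label{Nk}
\mathcal N_k\le2\max_x\psi_k(v(t_0,x)).
\end{equation}
So $\max_xa_k\cdot v$ increases by at most $\lambda^{-1}\log2$ on any time interval of length $\tau_0$. Iterating proves (i).

\medskip
\emph{Step 3. Estimate of the H\"older norm.}

Constants may now depend on $R$ and $\tau_1$, and we may assume $\tau_1\le\tau_0$. Fix $t\in[t_0+\tau_1,t_1]$, and apply the preceding steps on $[t-\tau_1,t]$, where $\mathcal N_k\le C$ by \eqref{Nk}. For $0<\tau\le\tau_1$, put
\[
I_x(\tau):=\int_0^\tau P_s\big(|\nabla v(t-s)|^2\big)(x)\,ds,\qquad\bar y:=P_\tau v(t-\tau)(x).
\]
Then $I_x(\tau_1)\le C$ and $|\bar y|\le R$. Since $\sum_k\beta_ka_k=0$,
\[
\Psi(y):=\sum_k\beta_k\big(e^{\lambda a_k\cdot(y-\bar y)}-1\big)=\sum_k\beta_k\big(e^{\lambda a_k\cdot(y-\bar y)}-1-\lambda a_k\cdot(y-\bar y)\big).
\]
As the $a_k$ span $\R^n$, $\Psi(y)$ is comparable to $|y-\bar y|^2$ for $|y|\le R$. The Gaussian Poincar\'e inequality gives
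\[
P_\tau\big(|v(t-\tau)-\bar y|^2\big)(x)\le2\tau I_x'(\tau).
\]
Now multiply \eqref{main}, with $t'=t-\tau$, by $\beta_ke^{-\lambda a_k\cdot\bar y}$, sum over $k$, and subtract $\sum_k\beta_k$ from both sides. For a constant $A$, which we may take larger than $4/\gamma$, we get
\begin{equation}\label{hole}
|v(t,x)-P_\tau v(t-\tau)(x)|^2+I_x(\tau)\le A\tau I_x'(\tau)+A\tau^{\gamma/2}.
\end{equation}
In particular $(\tau^{-1/A}I_x)'\ge-\tau^{\gamma/2-1/A-1}$. Integrating from $\tau$ to $\tau_1$ gives $I_x(\tau)\le C\tau^{1/A}$, uniformly in $x$.

Let $x,x'$ be such that $\varrho:=|x-x'|\in(0,\tau_1/2]$. By the mean value theorem, there is $\tau\in[\varrho,2\varrho]$ with
\[
\tau(I_x'+I_{x'}')(\tau)\le2(I_x+I_{x'})(2\varrho)\le C\varrho^{1/A}.
\]
Use \eqref{hole} at $x$ and $x'$, together with $|\nabla P_\tau v(t-\tau)|\le CR\tau^{-1/2}$. This gives
\[
|v(t,x)-v(t,x')|\le C\varrho^{1/(2A)}+C\varrho^{1/2},
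\]
which proves (ii) with $\alpha=1/(2A)$. \qed

\section{Global solution: the proof of Theorem~\ref{global}}

Take a sequence $\eps\to0$ along which $Z_\eps\to Z$ almost surely, and fix a realization for which this holds. The models $Z_\eps$ are then uniformly bounded on each compact time interval. We first construct the reference solution and its corrector.

\begin{lem}\label{corrector}
For each $T>0$ there are $\tau\in(0,1/4]$ and $K$ with the following property. For all $\eps$ in the sequence and all $s\in[-1,T]$, the solution $Y_\eps$ of \eqref{renorm} with $Y_\eps(s)=0$ exists on $[s,s+4\tau]$. On $[s+\tau,s+4\tau]$, we have $\|Y_\eps(t)\|_{C^\gamma}\le K$, and
\[
B_\eps q:=2\Gamma(\nabla Y_\eps,q)+M_\eps q,\qquad q\in E,
\]
satisfies $(\mathscr A3)$ with constant $K$.
\end{lem}

\begin{proof}
All bounds below depend on the model only through its norm, so they are uniform in $\eps$ and $s$. By Lemma~\ref{local}, for small $\tau$ the abstract solution $\mathbf Y$ with zero initial value is bounded in $\mathcal D^{\mu,\eta}$ on $(s,s+4\tau]$. It takes values in the solution sector $\mathcal U$, whose non-polynomial symbols have degree at least $\gamma$. Lemma~\ref{calculus}(iii) gives the bound on $Y_\eps$.

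Let $\mathcal V_0$ be the polynomial sector, and put
\[
\mathcal V_{j+1}:=\mathcal V_0+\mathcal I(\mathscr D\mathcal U\cdot\mathscr D\mathcal V_j),\qquad\mathcal V:=\bigcup_j\mathcal V_j .
\]
By induction, $\mathcal V$ is a subsector of $\mathcal U$, and its non-polynomial symbols have degree at least $(\gamma-1)+0+2=1+\gamma$. In particular $\mathscr D\mathcal V$ has regularity $0$.

For $p$ in the standard basis of $E$, consider the equation
\begin{equation}\label{Vp}
\mathbf V=\mathcal P\big(2\Gamma(\mathscr D\mathbf Y,p+\mathscr D\mathbf V)+\Gamma(p+\mathscr D\mathbf V)\big)
\end{equation}
in the unit ball of $\mathcal D^{\mu,1+\eta/2}$, for $\mathbf V$ with values in $\mathcal V$. We have
\[
\mathscr D\mathbf Y\in\mathcal D^{\mu-1,\eta-1}_{\gamma-1},\qquad p+\mathscr D\mathbf V\in\mathcal D^{\mu-1,\eta/2}_0 .
\]
By Lemma~\ref{calculus}(i), the argument of $\mathcal P$ is a bounded Lipschitz function of $\mathbf V$ with values in $\mathcal D^{\mu+\gamma-2,\eta-1}_{\gamma-1}$. Note that $\mu+\gamma-2>0$. Apply Lemma~\ref{calculus}(ii) with $\nu=\eta/2$. After truncation at order $\mu$, the right side of \eqref{Vp} has norm and Lipschitz constant at most $C\tau^{\eta/4}$ in $\mathcal D^{\mu,1+\eta/2}$. So for small $\tau$ there is a fixed point, of norm at most $C\tau^{\eta/4}$.

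Let $V^p$ be its reconstruction. Since $1+\eta/2>1$, the norm bounds the coefficient of $X$, and hence $|\nabla V^p|\le C\tau^{\eta/4}$. By Lemma~\ref{calculus}(iii), $[V^p]_{1+\gamma}\le C(\tau)$ on $[s+\tau,s+4\tau]\times\T^d$.

The sum $\mathbf H=\mathbf Y+\mathbf V$ solves $\mathbf H=\mathcal P(\Gamma(p+\mathscr D\mathbf H)+\Xi)$. Apply Lemma~\ref{local}(ii) to $\mathbf H$ and to $\mathbf Y$, and subtract. We find that $V^p$ is smooth for $t>s$ and that
\[
LV^p=B_\eps(p+\nabla V^p)+\Gamma(p+\nabla V^p).
\]
The last term is uniformly bounded. Define $V$ by $Vp:=V^p$ on the basis, and fix $\tau$ so small that $|\nabla V|\le1/2$. Then $(\mathscr A3)$ holds.
\end{proof}

Let $h$ be the maximal solution with $h(0)=h_0$, and let $T^*$ be its explosion time. Fix $T>0$, with $\tau$ and $K$ as in Lemma~\ref{corrector}. On any subinterval of $[s+\tau,s+4\tau]\cap(0,\infty)$ on which $h_\eps$ exists, the difference $v:=h_\eps-Y_\eps$ is a smooth solution of \eqref{veq} with $B=B_\eps$.

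\medskip
\emph{Step 1. The uniform bound.}

Let $t<T\wedge T^*$. For small $\eps$, the solution $h_\eps$ exists on $[0,t]$. Divide $[0,t]$ into at most $1+T/\tau$ intervals of length at most $\tau$. On such an interval $[t',t'']$, take $s=t'-\tau$ and apply Theorem~\ref{apriori}(i). On the first interval, we start at a positive time and use the continuity of $h_\eps$ at time $0$. Since $|Y_\eps|\le K$, the quantity $\max_xa_k\cdot h_\eps$ increases on each interval by at most a constant independent of $\eps$ and $h_0$.

By $(\mathscr A2)$, $\max_ka_k\cdot y$ is comparable to $|y|$. Hence
\begin{equation}\label{epsbound}
\sup_{t'\le t}\|h_\eps(t')\|_\infty\le C\|h_0\|_\infty+C_T .
\end{equation}
Letting $\eps\to0$, we get the same bound for $h$ on $[0,T\wedge T^*)$.

\medskip
\emph{Step 2. Non-explosion.}

Suppose that $T^*<T$. Take $s=T^*-4\tau$, choose $t_0>0$ in $[T^*-3\tau,T^*)$, and put $\tau_1:=(T^*-t_0)/2$. Let $t\in[t_0+\tau_1,T^*)$. For small $\eps$, the function $v$ is defined on $[t_0,t]$, and by \eqref{epsbound} it is bounded there by a constant independent of $\eps$ and $t$.

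Theorem~\ref{apriori}(ii) and Lemma~\ref{corrector} now give $\|h_\eps(t)\|_{C^\alpha}\le C$, where $\alpha\in(0,\eta]$ and $C$ are independent of $\eps$ and $t$. This bound passes to the uniform limit $h(t)$. It contradicts the explosion criterion of Lemma~\ref{local}(i). Since $T$ was arbitrary, $T^*=\infty$, and \eqref{supbound} follows from Step 1. The exceptional null set does not depend on $h_0$.

\medskip
\emph{Step 3. Convergence.}

Applying the preceding steps to the constant sequence $Z_\eps$ shows that each $h_\eps$ is global. Every sequence $\eps\to0$ has a subsequence along which $Z_\eps\to Z$ almost surely. Along it, $h_\eps\to h$ almost surely and uniformly on $[0,T]\times\T^d$, by Lemma~\ref{local}(i). This gives convergence in probability. \qed

\section{Two components: the proof of Theorem~\ref{two}}

Suppose that (a) holds. For $q\ne0$, put $a:=(-q_2,q_1)$. Then $a^\top p=0$ means that all columns of $p$ are multiples of $q$, and $a\cdot g(q)=\mathcal C(q)$. So $a$ is a barrier direction exactly when $\mathcal C(q)<0$. Any three distinct lines in $\R^2$ can be mapped linearly to any other three. In suitable coordinates, $\mathcal C$ is therefore a nonzero multiple of $\mathrm{Re}\,(q_1+iq_2)^3$. In these coordinates the set $\{\mathcal C<0\}$ contains three vectors at angles of $2\pi/3$, and they positively span $\R^2$. This proves (b).

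Adding $\ell(q)q$ to $g$ does not change the barrier directions. So (b) implies (c), by Theorem~\ref{global}.

Finally, suppose that (a) fails. Since the discriminant is nonzero, $\mathcal C$ is the product of a nonzero linear form and a positive definite quadratic form. The change of unknown $h=S\tilde h$ replaces $\mathcal C$ by $(\det S)^{-1}\mathcal C\circ S$. We first normalize the quadratic form, then rotate, and then multiply $S$ by a scalar. In this way we may assume that
\[
\mathcal C(q)=q_2(q_1^2+q_2^2).
\]
This is the cubic form of the complex square $g_0(q)=(q_1^2-q_2^2,\,2q_1q_2)$. Thus $q_1(g_0-g)_2=q_2(g_0-g)_1$, which implies $g_0(q)=g(q)+\ell(q)q$ for a linear form $\ell$.

Take the coupling $g_0$ and the noise $\xi=0$. As long as the solution exists, $e^{h^1+ih^2}$ solves the heat equation and does not vanish. Choose $h_0=(0,3\sin2\pi x_1)$. By symmetry, $P_t(e^{3i\sin2\pi x_1})(0)$ is real. It equals $1$ at $t=0$, and as $t\to\infty$ it tends to the Bessel function value $J_0(3)<0$. It therefore vanishes at some finite time, and the solution explodes. So (c) fails. \qed

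\medskip
For the Erta\c s--Kardar model \eqref{EK},
\[
\mathcal C(q)=\tfrac12q_2\big((2\lambda_\perp-\lambda_\parallel)q_1^2-\lambda_\times q_2^2\big),
\]
so (a) holds exactly when $\lambda_\times(2\lambda_\perp-\lambda_\parallel)>0$. An example is $(\lambda_\parallel,\lambda_\times,\lambda_\perp)=(-3,1,-1)$, for which the Jacobian $Dg(0,1)$ has eigenvalues $\pm i$. Couplings that are trilinear for some covariance, or that decouple in real coordinates, have Jacobians with real spectrum. This coupling thus belongs to neither class, and by Theorem~\ref{global} its solutions are global.

\end{document}
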